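\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\def\er{\mathbb R}
\def\rn{\mathbb R^n}
\def\es{\mathbb S}
\def\zet{\mathbb Z}
\def\RP{\mathbb{RP}}
\def\E{\mathcal E}
\def\U{\mathcal U}
\def\C{\mathcal C}
\def\T{\mathcal T}
\def\eps{\varepsilon}
\def\phi{\varphi}
\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}
\def\loc{\operatorname{loc}}
\def\id{\operatorname{id}}
\def\med{\operatorname{med}}
\def\Emb{\operatorname{Emb}}
\def\Top{\operatorname{Top}}

\title[Ball--Evans approximation above half the dimension]
{Failure of the Ball--Evans approximation above half the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

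\begin{document}

\begin{abstract}
Let $n=10$ or $n\geq 12$ and let $\lceil n/2\rceil<p<\lfloor(2n-2)/3\rfloor$. We construct a homeomorphism $f\in W^{1,p}$ of a ball in $\rn$, with $J_f>0$ a.e.\ and $f^{-1}\in W^{1,1}$, which is not a $W^{1,p}$ limit of diffeomorphisms, of piecewise affine homeomorphisms, or even of locally Lipschitz homeomorphisms. For these exponents the sign of the Jacobian gives no obstruction to approximation. We find a second obstruction, which comes from the Hopf map.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\rn$ be a domain and let $f\colon\Omega\to f(\Omega)\subset\rn$ be a Sobolev homeomorphism. We ask how much of the behaviour of diffeomorphisms is shared by $f$.

For the inverse function theorem much is known. Cs\"ornyei, Hencl and Mal\'y \cite{CHM} proved that
$$
f\in W^{1,n-1}_{\loc}(\Omega,\rn)\ \Rightarrow\ f^{-1}\in BV_{\loc}(f(\Omega),\rn).
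$$
For $n=3$, Hencl, Kauranen and Luisto \cite{HKL} characterized the $BV$ homeomorphisms with $BV$ inverse (see also \cite{HKM}). Their conditions are that the distributional adjugate is a measure and that almost every coordinate slice of $f$ is a limit of polyhedral surfaces of bounded area. Their main tool is the topological degree on slices.

One would like to approximate $f$ itself, and not only its slices. The \emph{Ball--Evans problem} \cite{Ball} asks whether every homeomorphism in $W^{1,p}$ is a $W^{1,p}$ limit of diffeomorphisms or of piecewise affine homeomorphisms. It comes from regularity theory and from finite element methods in Nonlinear Elasticity, and it is Open Problem~1 in the survey \cite{H}. The answer is
$$
\begin{aligned}
&\text{positive for }n=2\text{ and }1\le p<\infty &&\text{\cite{IKO}, \cite{HP}},\\
&\text{positive for }n=3\text{ and }1\le p<\infty &&\text{(the recent preprints \cite{O})},\\
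&\text{negative for }n\geq4\text{ and }1\le p<\lfloor n/2\rfloor &&\text{\cite{HV}, \cite{CHT}}.
\end{aligned}
$$
The counterexamples of Hencl and Vejnar \cite{HV} and of Campbell, Hencl and Tengvall \cite{CHT} have a Jacobian whose sign disagrees with the topological orientation on a set of positive measure; see also \cite{CDH}. By a theorem of Hencl and Mal\'y \cite{HM} this is impossible for $p>\lfloor n/2\rfloor$. One may therefore hope for a positive answer for these exponents, at least if $J_f>0$ a.e.\ and the inverse is weakly differentiable. We show that the answer is negative for a range of exponents that reaches from about $n/2$ to about $2n/3$.

\begin{thm}\label{main}
Let $n=10$ or $n\geq12$ and let $\Omega\subset\rn$ be a bounded domain. There is a homeomorphism $f\colon\Omega\to\Omega$, equal to the identity outside a compact subset of $\Omega$, with the following properties.
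\begin{enumerate}
\item[(i)] $f\in W^{1,p}(\Omega,\rn)$ for every $p<\lfloor(2n-2)/3\rfloor$, and $f^{-1}\in W^{1,1}(\Omega,\rn)$.
\item[(ii)] $J_f>0$ a.e., and both $f$ and $f^{-1}$ map null sets to null sets.
\item[(iii)] If $p>\lceil n/2\rceil$, then $f$ is not a limit in $W^{1,p}_{\loc}(\Omega,\rn)$ of homeomorphisms that are differentiable a.e.
\end{enumerate}
In particular, the Ball--Evans problem has a negative answer for
$$
\Bigl\lceil \frac n2\Bigr\rceil<p<\Bigl\lfloor\frac{2n-2}3\Bigr\rfloor .
$$
\end{thm}

The assumption on $n$ says exactly that this interval is nonempty. In (iii) we do not require uniform convergence, and the approximating homeomorphisms may have any images and any boundary values. Differentiability is meant in the classical sense. Thus (iii) excludes diffeomorphisms, piecewise affine homeomorphisms, locally Lipschitz homeomorphisms and, by \cite{V}, all homeomorphisms in $W^{1,q}_{\loc}$ with $q>n-1$. A consequence is a Lavrentiev gap for a convex functional of standard growth, caused by the injectivity constraint alone (Corollary \ref{gap}). The upper bound for $p$ comes from a general position argument, and we do not know what happens above it.

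Property (iii) follows from a new necessary condition for approximation. The derivatives of a homeomorphism at two points are joined by a natural path of difference quotients, which are odd mappings of the sphere. We call the two points \emph{coherent} if this path can be deformed into the linear group (see Definition \ref{coh} below). The mere existence of the path says that the two Jacobians have the same sign. Coherence is the next homotopy condition, and the degree does not detect it.

\begin{thm}\label{necessary}
Let $n\geq6$ and $\lceil n/2\rceil<p<\infty$. Let $\Omega\subset\rn$ be a convex domain and let $f\in W^{1,p}_{\loc}(\Omega,\rn)$ be a homeomorphism. Then a.e.\ point $x$ with $J_f(x)\neq0$ is regular, and $\gamma_f(x,0)=Df(x)$ there.

Assume in addition that $f$ is a limit in $W^{1,p}_{\loc}$ of homeomorphisms that are differentiable a.e., and let $h\in\rn$. Then for a.e.\ $x$ such that $x$ and $x+h$ are regular, these two points are coherent.
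\end{thm}

Several ideas are taken from earlier work. Squeezing a Cantor set of positive measure onto a thin one, acting there along the fibres of a projection, and stretching back is the scheme of \cite{HV} and \cite{CHT}. Control of a topological invariant by the Sobolev embedding on sets of dimension about $n/2$ is the method of \cite{HM}. The study of an embedding through the odd mapping $f(x)-f(y)$, and the special role of the ratio $2/3$, are familiar from the Haefliger--Weber theory \cite{W}. Mappings of spheres into polyhedra of half the dimension that separate antipodal points appear in Izydorek and Jaworowski \cite{IJ}; the mapping $\phi$ below is an explicit variant. The homotopy groups of the space of odd mappings were studied by Becker and Schultz \cite{BS}.

We finish the introduction with the precise definitions. For $v\in\rn$ put $v_0=0$, and let $\med v$ be the median of the numbers $v_0,\dots,v_n$ (the mean of the two middle ones if $n$ is odd). With $e_0=-(e_1+\dots+e_n)$ we set
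$$
\phi(v)=\sum_{i=0}^n\max\{v_i-\med v,0\}\,e_i .
$$
We shall see that $\phi(v)-\phi(-v)=v$, although the range of $\phi$ has dimension only $\lceil n/2\rceil$.

\begin{definition}
Let $\E$ be the space of continuous odd mappings $\es^{n-1}\to\rn\setminus\{0\}$ with the uniform metric. We regard $GL(n)$ as a subset of $\E$. For a homeomorphism $f$, a point $x\in\Omega$ and small $r>0$ we define $\gamma_f(x,r)\in\E$ by
$$
\gamma_f(x,r)(v)=\frac{f(x+r\phi(v))-f(x+r\phi(-v))}{r}.
$$
The point $x$ is \emph{regular} if $\gamma_f(x,0):=\lim_{r\to0+}\gamma_f(x,r)$ exists and belongs to $GL(n)$.
\end{definition}

\begin{definition}\label{coh}
Let $\Omega$ be convex and let $x$ and $x+h$ be regular points. Let $\Gamma_f(x,h)$ be the path in $\E$ traced by $\gamma_f$ along the broken line with vertices
$$
(x,0),\quad(x,r),\quad(x+h,r),\quad(x+h,0).
$$
Its homotopy class does not depend on the small number $r>0$. We say that $x$ and $x+h$ are \emph{coherent} if $\Gamma_f(x,h)$ is homotopic in $\E$, with fixed endpoints, to a path in $GL(n)$.
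\end{definition}

\section{Preliminaries}

Throughout the paper $m=\lceil n/2\rceil$. We write $|A|$ for the Lebesgue measure of $A$ and $I$ for the identity matrix. An embedding is an injective continuous mapping.

\subsection{Sobolev functions on planes}
For a linear subspace $V\subset\rn$ and a continuous function $u$ we put
$$
u^V(x)=\sup_{y\in V\setminus\{0\}}\frac{|u(x+y)-u(x)|}{|y|}.
$$

\begin{lemma}\label{planes}
Let $\dim V=m<p<\infty$ and let $u,u_j\in W^{1,p}(\rn)$ be continuous.
\begin{enumerate}
\item[(a)] For a.e.\ $x$ we have $u(x+y)=u(x)+Du(x)y+o(|y|)$ as $y\to0$ in $V$.
\item[(b)] Let $u_j\to0$ in $W^{1,p}$ and let $K$ be a compact polyhedron with $\dim K\le m$. Then along a subsequence, for a.e.\ $x$ we have $u_j^V(x)\to0$ and $u_j\to0$ uniformly on $x+K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $q\in(m,p)$. On a.e.\ plane parallel to $V$, Morrey's inequality bounds $(u^V)^q$ by a constant times the maximal function of $|Du|^q$ in that plane. The maximal theorem and the Fubini theorem give
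$$
\|u^V\|_{L^p(\rn)}\le C\|Du\|_{L^p(\rn)}.
$$
This implies (a) by the density of smooth functions, and also the first claim in (b). If $\sigma$ is a simplex of $K$ with vertex $b$, parallel to an $m$-dimensional subspace $V'$, then on $x+\sigma$ we have $|u_j|\le|u_j(x+b)|+u_j^{V'}(x+b)\diam\sigma$. This gives the second claim.
\end{proof}

\begin{lemma}\label{glue}
Let $1\le p<\infty$ and let $u$ be a continuous function with compact support in $\rn$. Suppose that $u$ vanishes on a compact set $A$, is locally Lipschitz outside $A$, and that $\int_{\rn\setminus A}|Du|^p<\infty$. Then $u\in W^{1,p}(\rn)$ and $Du=0$ a.e.\ on $A$.
\end{lemma}

\begin{proof}
The functions $\operatorname{sgn}u\cdot\max\{|u|-\eps,0\}$ are Lipschitz and vanish near $A$. As $\eps\to0$ they converge uniformly to $u$, and their gradients converge in $L^p$.
\end{proof}

\subsection{Tame mappings}\label{sec:tame}
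We call a mapping on an open set \emph{tame} if it is Lipschitz and semialgebraic on every simplex contained in that set. Compositions of tame mappings are tame. The sets of a semialgebraic family have a uniformly bounded number of components, see \cite[Chapter 3]{vdD}. We use two standard consequences.
\begin{enumerate}
\item[(T1)] The arcs of a semialgebraic family in a bounded set have uniformly bounded lengths. This follows from Crofton's formula.
\item[(T2)] For a semialgebraic family of uniformly Lipschitz functions on a compact interval, the derivatives are bounded in $BV$. Indeed, they are bounded and piecewise monotone with a bounded number of pieces.
\end{enumerate}

\subsection{Weighted mappings}\label{sec:weights}
Suppose that a positive weight is assigned to every vertex of a locally finite triangulation. On a simplex with vertices $b_0,\dots,b_n$, weights $\alpha_0,\dots,\alpha_n$ and barycentric coordinates $t_0,\dots,t_n$ we set
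$$
\Psi=\frac{\sum_i\alpha_it_ib_i}{\sum_i\alpha_it_i}.
$$
This defines a tame homeomorphism, which we call a \emph{weighted mapping}. It preserves every simplex and maps segments in a simplex onto segments. Its inverse is the weighted mapping with the reciprocal weights. Moving all weights linearly to $1$ gives an isotopy to the identity.

Weighted mappings approximate the usual singular retraction onto a skeleton.

\begin{lemma}\label{collapse}
Let $\Delta$ be an $n$-simplex as above, let $k<n$ and $1\le p<k+1$. Put
$$
R=\frac{t_0b_0+\dots+t_kb_k}{t_0+\dots+t_k}.
$$
Then $\int_\Delta|DR|^p\le C|\Delta|$, where $C$ depends only on $p$ and on the shape of $\Delta$.

Let $G\colon\Delta\to\rn$ be Lipschitz, semialgebraic and equal to the identity on the face spanned by $b_0,\dots,b_k$. If $\alpha_0=\dots=\alpha_k=1$ and $\max_{i>k}\alpha_i\to0$, then $D(G\circ\Psi)\to DR$ in $L^p(\Delta)$.
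\end{lemma}

\begin{proof}
Put $T=t_0+\dots+t_k$. For weights not exceeding $1$ we have
$$
|D\Psi|=\frac{\bigl|\sum_i\alpha_i(b_i-\Psi)\otimes Dt_i\bigr|}{\sum_i\alpha_it_i}\le\frac CT,
$$
and the same bound holds for $DR$. The function $T$ is comparable to the distance from a face of codimension $k+1$, so $T^{-p}$ is integrable. This proves the first claim and provides an $L^p$ majorant for $D(G\circ\Psi)$.

On a compact segment in the interior of $\Delta$ the mappings $G\circ\Psi$ are uniformly Lipschitz and converge uniformly to $G\circ R=R$. By (T2) their derivatives along the segment converge in $L^1$. By the Fubini theorem $D(G\circ\Psi)\to DR$ in measure, and hence in $L^p$.
\end{proof}

\subsection{Spaces of embeddings}
Let $B$ be an open ball centred at $0$. Let $\Emb(B)$ be the space of embeddings $B\to\rn$ that fix $0$, and let $\Top(n)$ be the group of homeomorphisms of $\rn$ that fix $0$. Both carry the compact-open topology. By Kister's theorem \cite{Ki} the restriction $\Top(n)\to\Emb(B)$ is a homotopy equivalence. By Kirby and Siebenmann \cite[Essay V, \S5]{KS} we have $\pi_i(\Top(n)/O(n))=0$ for $i\le2$ and $n\ge5$. We need the following consequence.

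\begin{thm}[\cite{Ki}, \cite{KS}]\label{KKS}
Let $n\ge5$. Every path in $\Emb(B)$ with endpoints in $GL(n)$ is homotopic, with fixed endpoints, to a path in $GL(n)$.
\end{thm}

\section{Properties of odd mappings}

For a continuous mapping $\psi\colon\es^{n-1}\to\rn$ we write
$$
\delta\psi(v)=\psi(v)-\psi(-v).
$$
If $\delta\psi\in\E$ and $g$ is an embedding, then $\delta(g\circ\psi)\in\E$. We denote by $\U$ the set of continuous odd mappings $\mu$ with $\|\mu-I\|_\infty<1$. It is a convex subset of $\E$.

\begin{lemma}\label{phi}
The mapping $\phi$ is continuous, positively homogeneous of degree one, and $\phi(v)-\phi(-v)=v$. Its range lies in a finite union $\Sigma$ of $m$-dimensional linear subspaces.
\end{lemma}

\begin{proof}
The median is continuous, homogeneous and odd. Hence
$$
\phi(v)-\phi(-v)=\sum_{i=0}^n(v_i-\med v)e_i=v.
$$
At most $\lfloor(n+1)/2\rfloor=m$ of the numbers $v_0,\dots,v_n$ exceed their median.
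\end{proof}

We put $\Sigma_1=\phi(\overline{B(0,1)})$ and $L=\max_{\es^{n-1}}|\phi|$.

\begin{lemma}\label{diff}
Let $n\geq5$ and let $g$ be an embedding of a convex domain. If $g$ is differentiable at $x$ and at $x+h$ with invertible derivatives, then these points are regular and coherent.
\end{lemma}

\begin{proof}
Let $B=B(0,2L)$. The mappings
$$
g_{y,r}(\xi)=\frac{g(y+r\xi)-g(y)}r,\qquad g_{y,0}=Dg(y),
$$
form a path in $\Emb(B)$ when $(y,r)$ runs through the broken line of Definition \ref{coh}. The continuous mapping $e\mapsto\delta(e\circ\phi)$ from $\Emb(B)$ to $\E$ is the identity on $GL(n)$ and takes this path to $\Gamma_g(x,h)$. It remains to apply Theorem \ref{KKS}.
\end{proof}

This is the only use of Theorem \ref{KKS}. For a diffeomorphism $g$ it is not needed, since letting $r\to0$ deforms $\Gamma_g(x,h)$ to the path $s\mapsto Dg(x+sh)$.

We now describe a loop in $\E$ which does not come from $GL(n)$. We write the points of $\rn$ as $(a,z)\in\er^{n-3}\times\er^3$, and we identify $\es^2$ with $\er^2\cup\{\infty\}$. The \emph{slope} of $z\in\er^3\setminus\{0\}$ is
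$$
\kappa(z)=\frac{(z_1,z_2)}{z_3}\in\es^2 .
$$
It is a continuous even function. Fix a mapping $\rho\colon\es^2\times[0,1]\to SO(3)$ such that
$$
\rho=I\quad\text{on}\quad\bigl(\es^2\times\{0,1\}\bigr)\cup\bigl(\{\infty\}\times[0,1]\bigr)
$$
and such that the induced mapping of the quotient $\es^3$ generates $\pi_3(SO(3))$. By simplicial approximation we may take $\rho$ Lipschitz and semialgebraic. Set
$$
\lambda_t(a,z)=\bigl(a,\rho(\kappa(z),t)z\bigr),\qquad\lambda_t(a,0)=(a,0).
$$
These mappings are odd and preserve the norm, and $\lambda_0=\lambda_1=I$. Their restrictions to $\es^{n-1}$ form a loop $\lambda$ in $\E$.

\begin{prop}\label{loop}
For $n\geq5$ the loop $\lambda$ is not freely homotopic in $\E$ to a loop in $GL(n)$.
\end{prop}

\begin{proof}
We use the Pontryagin construction, see \cite[\S7]{Mi}. For a loop $\mu_t$ in $\E$, $t\in\er/\zet$, consider the tangent field
$$
\xi(v,t)=\mu_t(v)-\langle\mu_t(v),v\rangle v .
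$$
It is odd in $v$. Hence it is a section of the pullback $E$ of the tangent bundle of $\RP^{n-1}$ to $\RP^{n-1}\times\er/\zet$. Let $N$ be the set of those zeros of $\xi$ at which $\langle\mu_t(v),v\rangle<0$. It is compact, because $\mu_t(v)\ne0$.

After a small perturbation $N$ is a closed $1$-manifold, and the derivative of $\xi$ identifies its normal bundle with $E$. Thus $TN\oplus E\cong\er\oplus E$ on $N$. Adding a fixed complement of $E$ we obtain a stable framing of $N$. A generic homotopy of loops gives a bordism with the same structure. Therefore the classes
$$
[N]\in H_1(\RP^{n-1};\zet_2)\qquad\text{and}\qquad[N]_{\rm fr}\in\Omega_1^{\rm fr}\cong\zet_2
$$
depend only on the free homotopy class of the loop.

A loop in $GL(n)$ that is freely homotopic to $\lambda$ has positive determinant, as the degree shows. It is therefore freely homotopic either to the constant loop $I$ or to one full rotation in a $2$-plane. In the first case $N=\emptyset$. In the second case $N=\RP^1\times\{1/2\}$, the section $\xi$ is transversal there, and $[N]\neq0$. It remains to show that $\lambda$ has $[N]=0$ and $[N]_{\rm fr}\ne0$.

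For $\lambda$ the set $N$ is given by $a=0$ and $\rho(\kappa(z),t)z=-z$. This forces $z_3\ne0$. So $N$ lies over a contractible chart of $\RP^{n-1}$, and $[N]=0$. On the closed hemisphere $\es^2_+=\{z_3\geq0\}$ choose a smooth family $O(z)\in SO(3)$ with $O(z)\nu=z$, where $\nu=(0,0,1)$, and put
$$
u(z,t)=O(z)^{-1}\rho(\kappa(z),t)O(z)\nu .
$$
The mapping $u\colon\es^2_+\times[0,1]\to\es^2$ sends the boundary to $\nu$, and $N=u^{-1}(-\nu)$. After a small perturbation of $\rho$ we may assume that $u$ is smooth near $N$ and that $-\nu$ is a regular value. At the points of $N$ the derivative of $\xi$ in a direction $(\dot a,0)$ is $(2\dot a,0)$. On $\{a=0\}$ the field $O(z)^{-1}\xi$ is the orthogonal projection of $u$ to $\nu^\perp$. Hence $[N]_{\rm fr}$ is the stable homotopy class of $u$.

Contracting $O$ to the constant $I$ shows that $u$ is homotopic, relative to the boundary, to $\rho(\kappa(z),t)\nu$. Evaluation at $\nu$ induces an isomorphism $\pi_3(SO(3))\to\pi_3(\es^2)$. Thus $u$ represents the Hopf class up to sign, and this class is stably nonzero.
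\end{proof}

\section{Twisting theorem for skeleta}\label{sec:twist}

In this section and the next we assume that $n=10$ or $n\geq12$, and we put $k=\lfloor(2n-5)/3\rfloor$. Then
\begin{equation}\label{k}
m\le k\le n-5,\qquad 3k\le2n-5,\qquad k+1=\Bigl\lfloor\frac{2n-2}3\Bigr\rfloor .
\end{equation}

Let $\C\subset(-1,1)^n$ be the $n$-th Cartesian power of a symmetric Cantor set of positive length, and let $\eta=1/(5L)$. By triangulating Whitney cubes we obtain a locally finite triangulation of $\rn\setminus\C$ whose simplices have finitely many shapes and satisfy
\begin{equation}\label{whitney}
\diam\Delta\le\eta\dist(\Delta,\C).
\end{equation}
Let $\T$ be its barycentric subdivision. We label the barycentre of an $i$-dimensional simplex by $i$. Then every $n$-simplex of $\T$ has exactly one vertex with each of the labels $0,\dots,n$.

Let $\Delta_1,\Delta_2,\dots$ be the $n$-simplices of $\T$ that meet a fixed closed ball containing $\C+\Sigma_1$ in its interior. We define three unions of faces of these simplices:
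\begin{itemize}
\item $X$ is the union of the $k$-dimensional faces with labels $0,\dots,k$;
\item $Z$ is the union of the opposite faces, with labels $k+1,\dots,n$;
\item $Y$ is the union of the edges with labels $n-1,n$.
\end{itemize}
The sets $X\cup\C$ and $Y\cup\C$ are compact. We construct a homeomorphism which fixes $X\cup\C$ pointwise but twists the space around it by the loop $\lambda$. The set $Y$ will serve only for the regularity of the inverse.

\begin{thm}\label{twist}
There is an isotopy $F_t$ of $\rn$, $0\le t\le1$, supported in a compact set, such that $F_0=\id$ and $F=F_1$ has the following properties.
\begin{enumerate}
\item[(a)] $F$ is the identity on $X\cup\C$ and on a neighbourhood of $Y$.
\item[(b)] $F$ and $F^{-1}$ are tame on $\rn\setminus\C$.
\item[(c)] If $\psi\colon\es^{n-1}\to X\cup\C$ is continuous and $\delta\psi\in\U$, then the loop $t\mapsto\delta(F_t\circ\psi)$ is freely homotopic to $\lambda$ in $\E$.
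\end{enumerate}
\end{thm}

We need two lemmas. Let $\Pi(a,z)=a$, and let $\Pi'\colon\rn\to\er^{n-1}$ forget the last coordinate. By a \emph{fibre} we mean a fibre of $\Pi$. Two distinct points $x,y$ form a \emph{vertical pair} if $\Pi'x=\Pi'y$.

\begin{lemma}\label{position}
There is a homeomorphism $S$ of $\rn$, equal to the identity outside a compact set and affine on the simplices of a locally finite subdivision of $\T$, such that $X'=S(X)$, $Y'=S(Y)$ and $\C'=S(\C)$ have the following properties.
\begin{enumerate}
\item[(a)] $\C'\subset\er^{n-3}\times\{0\}$, the sets $\Pi(X')$, $\Pi(Y')$, $\Pi(\C')$ are pairwise disjoint, and $\Pi$ is injective on each simplex of $X'$.
\item[(b)] A fibre which contains a vertical pair of $X'$ contains no third point of $X'$. Moreover, $\Pi|_{X'}$ is injective near each of the two points.
\item[(c)] If every neighbourhood of $x\in X'$ contains a vertical pair of $X'$, then $x$ is the only point of $X'$ in its fibre.
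\end{enumerate}
\end{lemma}

\begin{proof}
The set $\C$ is defined by a nested system of closed cubes starting with $[-1,1]^n$, in which every cube contains its $2^n$ disjoint children in its interior. Take a second such system with the same initial cube, with diameters tending to zero, and with all centres on the $x_1$-axis. Each cube with its children removed can be mapped onto its counterpart by a piecewise affine homeomorphism which has the form $x\mapsto sx+b$, $s>0$, on every boundary component. It suffices to shrink the children, move them, and expand them again. These mappings and the identity outside $[-1,1]^n$ extend to a homeomorphism $S_0$ of $\rn$ which takes $\C$ into the $x_1$-axis.

Subdivide $\T$ so that $S_0$ is affine on the simplices. Let $\zeta_j$ be the hat functions of the image triangulation at the vertices in $S_0(X\cup Y)$, extended by zero. Choose $\eps_j>0$ with $\sum_j\eps_j\operatorname{Lip}\zeta_j<1$ and put
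$$
S=\Bigl(\id+\sum_j\zeta_j\xi_j\Bigr)\circ S_0 ,
$$
where the vectors $\xi_j$ are independent and uniformly distributed in $B(0,\eps_j)$. This is a homeomorphism, and $S=S_0$ on $\C$. We claim that (a)--(c) hold almost surely. We use the following fact countably many times. If a system of $N$ independent linear equations for the positions of the vertices depends polynomially on fewer than $N$ parameters, then almost surely it is not satisfied for any value of the parameters.

Since $k+1<n-3$, the sets $\Pi(X')$, $\Pi(Y')$ and the $x_1$-axis are pairwise disjoint. Also, any $n-2$ vertices of $X'$ have affinely independent images under $\Pi$, and any $n$ of them have affinely independent images under $\Pi'$. In particular (a) holds.

Suppose that $x,y,y'\in X'$ are distinct, $\Pi'x=\Pi'y$ and $\Pi x=\Pi y'$. Consider their three vectors of barycentric coordinates, indexed by all vertices. If these vectors are collinear, then the support of the middle one contains the other two supports. So the three points lie in one simplex, which contradicts (a). Otherwise we have $(n-1)+(n-3)$ independent equations with at most $3k<2n-4$ parameters. This proves the first part of (b).

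Suppose that $\Pi|_{X'}$ is not injective in any neighbourhood of $x$. Then $x\in\sigma\cap\tau$ for two simplices such that $\Pi$ is not injective on $\sigma\cup\tau$. Together they have at least $n-1$ vertices, and so $\dim(\sigma\cap\tau)\le2k-n+2$. A vertical pair containing such a point $x$ means $n-1$ independent equations with at most $3k-n+2<n-1$ parameters. This proves the second part of (b).

Finally let $x$ be as in (c). The same argument with $\Pi'$ shows that $x$ lies in a simplex of dimension at most $2k-n$. A second point in its fibre means $n-3$ independent equations with at most $3k-n<n-3$ parameters.
\end{proof}

Put $W=\er^{n-3}\setminus\Pi(\C')$. By Lemma \ref{position}\,(a) and compactness, $\Pi$ maps both $X'$ and $Y'$ properly into $W$. We set
$$
\begin{aligned}
X_a&=\{z\in\er^3:\ (a,z)\in X'\},\\
M&=\{a\in W:\ X_a\text{ has at least two points}\},\\
P&=\{(a,z,z'):\ z,z'\in X_a,\ z\neq z'\}.
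\end{aligned}
$$
A fibre may contain more than two points of $X'$. Nevertheless, up to homotopy the slope of a pair depends only on the fibre.

\begin{lemma}\label{slope}
There is a continuous mapping $w_0\colon M\to\es^2$ such that the mappings $\kappa(z-z')$ and $w_0(a)$ from $P$ to $\es^2$ are homotopic through mappings that are symmetric in $z$ and $z'$.
\end{lemma}

\begin{proof}
Let $M_0\subset M$ consist of the points whose fibre contains a vertical pair of $X'$. This set is closed in $M$. Indeed, let $a_j\in M_0$ converge to $a\in M$. By properness the corresponding vertical pairs subconverge to two points of $X'$ over $a$, and these are distinct by Lemma \ref{position}\,(c).

By Lemma \ref{position}\,(b) and properness, $M_0$ has an open neighbourhood $U$ in $M$ on which $X_a$ consists of exactly two points, which locally depend continuously on $a$. Let $\kappa_0(a)$ be the slope of their difference. The function $\kappa_0$ is continuous on $U$ and vanishes exactly on $M_0$. Choose a continuous function $\chi\colon M\to[0,1]$ which equals $1$ on $M_0$ and whose support in $M$ lies in $U$. Put $w_0=\kappa_0/\chi$ on $U$ and $w_0=\infty$ elsewhere. The required homotopy is
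$$
\frac{\kappa(z-z')}{1-s+s\chi(a)},\qquad 0\le s\le1 .
$$
Both quotients are continuous mappings into $\es^2$, because the numerator and the denominator never vanish together.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twist}]
\emph{Step 1: a ball around $X_a$.}
The images under $\Pi$ of the simplices of $X'$ form a locally finite family in $W$. Triangulate $W$ so that each of them is a subcomplex. Take the triangulation so fine that every simplex which meets $\Pi(X')$ is disjoint from $\Pi(Y')$ and has diameter smaller than its distance from $\Pi(\C')$. The triangulation lifts to a subdivision of $X'$, and $M$ is a union of open simplices. Let $\mathcal W$ be the barycentric subdivision.

For a vertex $b$ of $\mathcal W$ with $X_b\ne\emptyset$ choose $c(b)\in X_b$ and put $d(b)=\diam X_b$. At the other vertices put $c(b)=0$ and $d(b)=0$. Extend $c$ and $d$ affinely to the simplices of $\mathcal W$, and by zero to $\Pi(\C')$. Since $X'\cup\C'$ is compact, Lemma \ref{position}\,(a) shows that the nonempty sets $X_b$ shrink to $\{0\}$ as $b$ approaches $\Pi(\C')$. Hence $c$ and $d$ are continuous on $\er^{n-3}$. They have compact support and vanish near $\Pi(Y')$.

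Every $(a,z)\in X'$ is a convex combination $\sum_bt_b(a)(b,z_b)$ with $z_b\in X_b$, where $t_b$ are the barycentric coordinates of $\mathcal W$. Therefore
\begin{equation}\label{ball}
|z-c(a)|\le d(a)\qquad\text{for all }z\in X_a .
\end{equation}

\emph{Step 2: extension of the slope.}
Let $M'$ be the union of the simplices of $\mathcal W$ whose vertices all lie in $M$. Every open simplex of $\mathcal W$ lies in the same open simplex of the original triangulation as one of its vertices. Hence $M'\subset M$. The formula
$$
\varrho(a)=\frac1{d(a)}\sum_bt_b(a)d(b)\,b
$$
defines a continuous mapping $\{d>0\}\to M'$, and $d\,|D\varrho|$ is bounded on each simplex. Let $a\in M$ lie in the open simplex $\sigma$ of the original triangulation, and let $b$ be the barycentre of $\sigma$. Then $t_b(a)d(b)>0$, so $d(a)>0$ and $\varrho(a)\in\sigma$. Thus $\varrho|_M$ is homotopic to the identity of $M$ along segments.

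Choose $w_1\colon M'\to\es^2$ which is homotopic to $w_0|_{M'}$ and is Lipschitz and semialgebraic on each simplex. For example, take a close piecewise affine approximation in $\er^3$ and project it radially to the unit sphere. Put $w=w_1\circ\varrho$. Then $d\,|Dw|$ is bounded on each simplex, and $w|_M$ is homotopic to $w_0$. By Lemma \ref{slope} there is a homotopy $\omega_s\colon P\to\es^2$, symmetric in $z$ and $z'$, with
\begin{equation}\label{omega}
\omega_0=w(a),\qquad\omega_1=\kappa(z-z').
\end{equation}

\emph{Step 3: the twist.}
Let $\theta(s)=\max\{0,\min\{1,2-s\}\}$. If $d(a)=0$ we put $H_t(a,z)=(a,z)$. Otherwise we put
$$
H_t(a,z)=\Bigl(a,\ c(a)+\rho\Bigl(w(a),\,t\,\theta\Bigl(\frac{|z-c(a)|}{d(a)}\Bigr)\Bigr)\bigl(z-c(a)\bigr)\Bigr).
$$
In each fibre $H_t$ rotates the spheres centred at $c(a)$, and it is the identity for $|z-c(a)|\geq2d(a)$. It moves points by at most $4d(a)$, and its inverse is obtained by replacing $\rho$ with $\rho^{-1}$. Hence $H_t$ is a compactly supported isotopy with $H_0=\id$. By \eqref{ball},
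\begin{equation}\label{rigid}
H_t(a,z)=\bigl(a,\,c(a)+\rho(w(a),t)(z-c(a))\bigr)\quad\text{if }z\in X_a\text{ and }d(a)>0 .
\end{equation}
It follows that $H_1$ is the identity on $X'\cup\C'$. It is also the identity near $Y'$.

Where $d>0$, the derivatives of $H_1$ and $H_1^{-1}$ are bounded by
$$
C\bigl(1+|Dc|+|Dd|+d\,|Dw|\bigr).
$$
So both mappings are tame on $W\times\er^3$. They equal the identity near every point $(a,z)$ with $a\in\Pi(\C')$ and $z\neq0$. Thus they are tame on $\rn\setminus\C'$, and
$$
F_t=S^{-1}\circ H_t\circ S
$$
satisfies (a) and (b).

\emph{Step 4: the loop.}
Let $Q$ be the space of ordered pairs of distinct points of $X'\cup\C'$. The pairs which lie in a common fibre form a closed subset, and by Lemma \ref{position}\,(a) we may identify it with $P$. We claim that the mappings
$$
(x,y,t)\mapsto H_t(x)-H_t(y)\qquad\text{and}\qquad(x,y,t)\mapsto\lambda_t(x-y)
$$
from $Q\times[0,1]$ to $\rn\setminus\{0\}$ are homotopic through mappings that are antisymmetric in $x,y$ and equal $x-y$ for $t=0$ and $t=1$.

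Both mappings have the first component $\Pi(x-y)$, and we keep it fixed. The second component of the homotopy is an $\er^3$-valued function of $(x,y,t,s)$ which is prescribed for $(t,s)\in\partial[0,1]^2$. On $P\times[0,1]^2$ we define it as
$$
\rho\bigl(\omega_s(a,z,z'),t\bigr)(z-z').
$$
This is antisymmetric and nonzero. By \eqref{omega} and \eqref{rigid} it has the prescribed values for $(t,s)\in\partial[0,1]^2$. Extend it, together with the prescribed values, to $Q\times[0,1]^2$ by the Tietze theorem, and take the antisymmetric part. Outside $P$ the first component is nonzero, so the claim follows.

Now let $\psi$ be as in (c). By the Alexander trick $S$ and $S^{-1}$ are isotopic to the identity. In particular $\delta(S\circ\psi)$ is joined in $\E$ to $\delta\psi$, and hence to $I$. With the claim we obtain free homotopies of loops
$$
\delta(F_t\circ\psi)\simeq\delta(H_t\circ S\circ\psi)\simeq\lambda_t\circ\delta(S\circ\psi)\simeq\lambda_t .
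$$
This proves (c).
\end{proof}

\section{Proof of main Theorem \ref{main}}

We have no estimate for the Lipschitz constants of $F$ near $\C$, and we do not need one. Composing $F$ with weighted mappings hides its large derivatives in sets that carry little energy. In the last step we use Theorem \ref{necessary}, which is proved independently in Section \ref{sec:nec}.

\begin{proof}[Proof of Theorem \ref{main}]
We work in $\rn$ and rescale at the end. We define
$$
f=G\circ\Psi,\qquad G=\Theta^{-1}\circ F,
$$
where $F$ is given by Theorem \ref{twist}, and $\Theta$ and $\Psi$ are weighted mappings of $\T$. The weights of $\Theta$ will be large at the vertices in $Y$, and the weights of $\Psi$ will be small at the vertices in $Z$. All other weights are $1$.

By \eqref{whitney}, $\Theta$ and $\Psi$ extend by the identity on $\C$ to homeomorphisms of $\rn$. They fix $X\cup\C$ pointwise and equal the identity outside a compact set. The same is true for the isotopies $\Theta_t$ and $\Psi_t$ from the identity described in Section \ref{sec:weights}. For any choice of the weights, $f$ and $f^{-1}$ are tame on $\rn\setminus\C$ and equal the identity on $\C$.

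Each $\Delta_i$ will impose conditions saying that certain weights at its vertices are large enough, or small enough. Every vertex belongs to finitely many simplices, so these conditions can be satisfied simultaneously.

\emph{Step 1: choice of $\Theta$ and regularity of the inverse.}
We have $f^{-1}=\Psi^{-1}\circ F^{-1}\circ\Theta$. Fix $\Delta=\Delta_i$ and a coordinate direction $e_j$. Then
\begin{equation}\label{lines}
\int_\Delta|D_jf^{-1}|=\int\operatorname{length}f^{-1}(\ell\cap\Delta)\;d\ell,
\end{equation}
where we integrate over the lines $\ell$ parallel to $e_j$. The set $\Theta(\ell\cap\Delta)$ is a segment in $\Delta$, and $F^{-1}(\Delta)$ meets only finitely many simplices. By (T1) the lengths in \eqref{lines} are bounded by a number $L_\Delta$ which does not depend on $\ell$ or on the weights of $\Theta$ and $\Psi$.

The face of $\Delta$ opposite to the edge $Y\cap\Delta$ has dimension $n-2$. Hence it has an open neighbourhood $U$ such that the lines $\ell$ which meet $U$ have measure less than $(\diam\Delta)^n/L_\Delta$. If the weights of $\Theta$ at both ends of the edge are large, then $\Theta(\Delta\setminus U)$ lies in the neighbourhood of the edge where $F=\id$. For the lines that miss $U$ the set $f^{-1}(\ell\cap\Delta)$ is then a segment in $\Delta$. So we can fix $\Theta$ in such a way that, for every choice of $\Psi$,
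\begin{equation}\label{inv}
\int_{\Delta_i}|Df^{-1}|\le C(\diam\Delta_i)^n\le C|\Delta_i|\qquad\text{for all }i.
\end{equation}

\emph{Step 2: choice of $\Psi$.}
The mapping $G$ is now fixed. It is tame on $\rn\setminus\C$ and equals the identity on $X\cup\C$. Let $R$ be the retraction of $\bigcup_i\Delta_i\setminus Z$ onto $X$ given on each $\Delta_i$ by the formula of Lemma \ref{collapse}. By \eqref{whitney} it extends continuously by the identity on $\C$. Fix exponents $1\le p_i<k+1$ increasing to $k+1$. By Lemma \ref{collapse} we may require that
\begin{equation}\label{energy}
\int_{\Delta_i}|Df-DR|^{p_i}\le|\Delta_i| .
\end{equation}

The compact set of differences $(Z\cap\Delta_i)-\Sigma_1$ lies in finitely many planes of dimension at most $(n-k-1)+m<n$, by \eqref{k}. Hence $Z\cap\Delta_i$ has an open neighbourhood $N_i$ with $|N_i-\Sigma_1|<2^{-i-1}|\C|$. It follows that
$$
\C_0=\bigl\{x\in\C:\ (x+\Sigma_1)\cap N_i=\emptyset\text{ for all }i\bigr\}
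$$
has positive measure. On $\Delta_i\setminus N_i$ the mapping $\Psi$ tends uniformly to $R$ as its weights in $Z$ tend to zero. Since $G=\id$ on $X$, we may also require that
\begin{equation}\label{near}
|G(y')-y'|\le\diam\Delta_i\quad\text{for }y\in\Delta_i\setminus N_i\text{ and }y'\in[\Psi(y),R(y)].
\end{equation}
We fix $\Psi$ so that \eqref{energy} and \eqref{near} hold for all $i$.

Let $p<k+1$. For all $i$ with $p_i\geq p$, \eqref{energy}, H\"older's inequality and Lemma \ref{collapse} give $\int_{\Delta_i}|Df|^p\le C_p|\Delta_i|$. Apart from these, the support of $f-\id$ meets only finitely many simplices of $\T$, and $f$ is Lipschitz on each of them. By Lemma \ref{glue} we obtain $f-\id\in W^{1,p}(\rn,\rn)$ and $Df=I$ a.e.\ on $\C$. In the same way \eqref{inv} gives $f^{-1}-\id\in W^{1,1}(\rn,\rn)$. This proves (i).

The homeomorphism $f$ is sense-preserving, locally bi-Lipschitz outside $\C$, and equal to the identity on $\C$. This proves (ii).

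\emph{Step 3: incoherent points.}
Let $G_t$ be the isotopy from $\id$ to $G$ which runs first through $F_t$ and then through $\Theta_t^{-1}\circ F$. Its second part fixes $X\cup\C$, so Theorem \ref{twist}\,(c) holds for $G_t$ as well. Let $f_t$ be the isotopy from $\id$ to $f$ which runs first through $\Psi_t$ and then through $G_t\circ\Psi$. Choose $h\in\rn$ so long that all $f_t$ equal the identity near $\C+h+\Sigma_1$.

By the first part of Theorem \ref{necessary}, a.e.\ $x\in\C_0$ is regular with $\gamma_f(x,0)=I$. Fix such a point $x$. Then $\Gamma_f(x,h)$ is a loop at $I$. As $f$ is defined on all of $\rn$, we may take $r=1$ in its definition. We show that this loop is freely homotopic to the reverse of $\lambda$.

For $y\in x+\Sigma_1$ and $s\in[0,1]$ put $R_s(y)=(1-s)\Psi(y)+sR(y)$. If $y\in\C$, then $R_s(y)=G(R_s(y))=y$. Otherwise $y\in\Delta_i\setminus N_i$ for some $i$, and $\diam\Delta_i\le\eta|y-x|$ by \eqref{whitney}. In both cases, by \eqref{near},
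\begin{equation}\label{cone}
|R_s(y)-y|\le\eta|y-x|,\qquad|G(R_s(y))-y|\le2\eta|y-x| .
\end{equation}
Recall that $4\eta L<1$. With $s=0$ we get $\gamma_f(x,r)\in\U$ for $0\le r\le1$. Moreover $\gamma_f(x+h,r)=I$ for these $r$. Since $\U$ is convex, every path with endpoints in $\U$ can be closed up inside $\U$, and the free homotopy class of the resulting loop is unchanged when the endpoints move in $\U$. In this sense $\Gamma_f(x,h)$ is represented by the path $s\mapsto\gamma_f(x+sh,1)$.

The mapping $(s,t)\mapsto\gamma_{f_t}(x+sh,1)$ of the unit square into $\E$ equals $I$ for $t=0$ and for $s=1$. Hence the reverse of $\Gamma_f(x,h)$ is represented by $t\mapsto\gamma_{f_t}(x,1)$. The first part of this path stays in $\U$, because $\Psi_t$ preserves the simplices and \eqref{whitney} holds. The second part is $t\mapsto\delta(G_t\circ\psi_0)$, where
$$
\psi_s(v)=R_s(x+\phi(v)),\qquad v\in\es^{n-1}.
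$$
By \eqref{cone} we have $\delta\psi_s\in\U$ and $\delta(G\circ\psi_s)\in\U$ for all $s$. Thus $\delta(G_t\circ\psi_s)$ is a homotopy of paths in $\E$ whose endpoints stay in $\U$. Finally, $\psi_1$ takes values in $X\cup\C$. By Theorem \ref{twist}\,(c) the loop $\delta(G_t\circ\psi_1)$ is freely homotopic to $\lambda$.

By Proposition \ref{loop}, the points $x$ and $x+h$ are not coherent, and this holds for a.e.\ $x\in\C_0$. Let $B$ be an open ball which contains $\C$, $\C+h$ and the support of $f-\id$. Theorem \ref{necessary} shows that (iii) holds in $B$. We conjugate $f$ by a similarity which takes $B$ into $\Omega$, and the proof is complete.
\end{proof}

\section{Necessary condition for approximation}\label{sec:nec}

In this section we prove Theorem \ref{necessary} and then derive the Lavrentiev gap. The first and the last part of $\Gamma_f(x,h)$ use only the values of $f$ on $m$-dimensional planes, where Lemma \ref{planes} applies. The middle part uses a set of dimension $m+1$, on which convergence in $W^{1,p}$ need not give uniform control. The next lemma shows that, for embeddings, its homotopy class is still determined on a set of dimension $m$.

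\begin{lemma}\label{transport}
Let $n\geq6$, $h\in\rn$, $r>0$ and $B=[0,h]+[-rL,rL]^n$. There is a compact $m$-dimensional polyhedron $K\subset B$ with the following property. For every embedding $f\colon B\to\rn$ there is $\eps>0$ such that, for every embedding $g\colon B\to\rn$ with $|f-g|<\eps$ on $K$, the paths
$$
s\mapsto\gamma_f(sh,r)\qquad\text{and}\qquad s\mapsto\gamma_g(sh,r),\qquad0\le s\le1,
$$
are homotopic in $\E$ by a homotopy which moves both endpoints along segments.
\end{lemma}

\begin{proof}
Triangulate the convex polytope $B$ with mesh less than $r/2$, so that $B\cap\Sigma$ and $B\cap(h+\Sigma)$ are subcomplexes. After a barycentric subdivision every simplex meets $\partial B$ in a face or not at all. Let $K$ be the $m$-skeleton.

Let $Q$ be the cell complex formed by the products $\sigma\times\tau$ of disjoint closed simplices. The group $\zet_2$ acts freely on $Q$ by exchanging the factors, and it acts on $\rn\setminus\{0\}$ by the change of sign. Let $Q_0=Q\cap(K\times K)$, and let $Q_1$ be the union of $Q_0$ and the $n$-skeleton of $Q$. The mappings
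$$
\hat f(x,y)=f(x)-f(y),\qquad\hat g(x,y)=g(x)-g(y)
$$
from $Q$ to $\rn\setminus\{0\}$ are equivariant. Put $\eps=\frac12\min_Q|\hat f|$. Then the linear homotopy between $\hat f$ and $\hat g$ does not vanish on $Q_0$.

We claim that this homotopy extends equivariantly to $Q_1$. By obstruction theory (see \cite[Section II.3]{tD}) it is enough to show that
\begin{equation}\label{vanish}
H^j_{\zet_2}\bigl(Q,Q_0;\pi_j(\es^{n-1})\bigr)=0\qquad\text{for }j=n-1,\ n.
\end{equation}
Let $A$ be the cellular chain complex of $Q$ modulo the cells $\sigma\times\tau$ with $\dim\sigma\le m$. A cell whose factors both have dimension greater than $m$ has dimension at least $2m+2\geq n+2$. So in degrees at most $n+1$ the chain complex of $(Q,Q_0)$ is the direct sum of two copies of $A$, which are exchanged by $\zet_2$. The groups in \eqref{vanish} are therefore the ordinary cohomology groups $H^j(A;\pi_j(\es^{n-1}))$.

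Filter $A$ by $\dim\sigma$. The union of the simplices disjoint from $\sigma$ is a deformation retract of $B\setminus\sigma$. Hence the first page of the spectral sequence is
$$
E^1_{i,l}=\bigoplus_{\dim\sigma=i}H_l(B\setminus\sigma)\quad\text{for }i>m,
$$
and it is zero for $i\le m$. If $\sigma\subset\partial B$, then $B\setminus\sigma$ is star-shaped. Otherwise it retracts radially onto $\partial B\setminus\sigma$, which is a sphere or a sphere with a simplex removed. Thus $B\setminus\sigma$ has the homology of a point or of $\es^{n-1}$. The row $l=0$ is the chain complex of $(B,K)$, and all other nonzero terms have total degree at least $m+n>n+1$. Consequently $H_j(A)=H_j(B,K)$ for $j\le n$. This group is free for $j=m+1$ and zero otherwise. As $n-1\geq m+2$, the universal coefficient theorem gives \eqref{vanish}.

Consider now the equivariant mapping
$$
\Phi\colon\es^{n-1}\times[0,1]\to Q,\qquad\Phi(v,s)=\bigl(sh+r\phi(v),\,sh+r\phi(-v)\bigr).
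$$
It takes values in $Q$, because the two points have distance $r$, and in $Q_0$ for $s=0,1$. Its domain has dimension $n$. By cellular approximation it is equivariantly homotopic, relative to $s=0,1$, to a mapping $\Phi'$ into $Q_1$. We obtain equivariant homotopies
$$
\hat f\circ\Phi\simeq\hat f\circ\Phi'\simeq\hat g\circ\Phi'\simeq\hat g\circ\Phi .
$$
For $s=0,1$ the first and the last are constant, and the middle one is linear. Division by $r$ gives the required homotopy of paths.
\end{proof}

\begin{proof}[Proof of Theorem \ref{necessary}]
The first statement follows from Lemma \ref{phi} and from Lemma \ref{planes}\,(a), applied to the finitely many subspaces $V$ that form $\Sigma$.

Let $g_j\to f$ in $W^{1,p}_{\loc}$, where the $g_j$ are homeomorphisms that are differentiable a.e. Fix $h$, a number $r>0$ and an open set $\Omega'\subset\subset\Omega$. Let $B$ and $K$ be as in Lemma \ref{transport}. Since $\Omega$ is convex, countably many choices of $r$ and $\Omega'$ cover all $x$ with $x,x+h\in\Omega$, in the sense that $x+B\subset\Omega'$. So it is enough to consider the points $x$ with this property.

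Let $u_j$ be the product of $g_j-f$ with a fixed cutoff function that equals $1$ on $\Omega'$. By Lemma \ref{planes}\,(b) we may pass to a subsequence such that the following holds for a.e.\ $x$ under consideration. All $g_j$ are differentiable at $x$ and $x+h$, they converge to $f$ uniformly on $x+K$, and for $y\in\{x,x+h\}$ we have
\begin{equation}\label{scales}
\sup_{0<s\le r}\|\gamma_{g_j}(y,s)-\gamma_f(y,s)\|_\infty\le2L\max_Vu_j^V(y)\to0 .
\end{equation}

Suppose that, in addition, $x$ and $x+h$ are regular points of $f$. Letting $s\to0$ in \eqref{scales} we see that $Dg_j(y)\to\gamma_f(y,0)$. So for large $j$ the segment between these two matrices lies in $GL(n)$. The set $\{\gamma_f(y,s):0\le s\le r\}$ is compact in $\E$. Hence for large $j$ all segments from $\gamma_f(y,s)$ to $\gamma_{g_j}(y,s)$ lie in $\E$. These segments and the homotopy of Lemma \ref{transport}, translated by $x$, fit together to a homotopy between $\Gamma_f(x,h)$ and $\Gamma_{g_j}(x,h)$ whose endpoints move in $GL(n)$. By Lemma \ref{diff} the points $x$ and $x+h$ are coherent for $g_j$. Therefore they are coherent for $f$.
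\end{proof}

\subsection{A Lavrentiev gap}

Without the injectivity constraint, the functional below has the same infimum over smooth mappings as over Sobolev mappings. For homeomorphisms this fails.

\begin{cor}\label{gap}
Let $n=10$ or $n\geq12$, let $\lceil n/2\rceil<p<\lfloor(2n-2)/3\rfloor$ and let $\Omega\subset\rn$ be a ball. There are $\Lambda>0$ and $u\in C^\infty(\overline\Omega,\rn)$ such that the infimum of
$$
\mathcal I(g)=\int_\Omega|Dg|^p+\Lambda|g-u|^2\;dx
$$
over the $W^{1,p}$ homeomorphisms of $\Omega$ that equal the identity near $\partial\Omega$ is strictly smaller than its infimum over all locally Lipschitz embeddings $\Omega\to\rn$.
\end{cor}

\begin{proof}
Here $|Dg|$ is the Euclidean norm. Let $f$ be given by Theorem \ref{main}. We claim that there is $j\in\mathbb N$ such that every locally Lipschitz embedding $g$ satisfies
$$
\int_\Omega|Dg|^p+j|g-f|^2\geq\int_\Omega|Df|^p+\frac1j .
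$$
Otherwise we obtain such embeddings $g_j$ with $g_j\to f$ in $L^2$ and $\limsup_j\|Dg_j\|_p\le\|Df\|_p$. They converge to $f$ weakly in $W^{1,p}$, and by uniform convexity also strongly. This contradicts Theorem \ref{main}\,(iii).

Put $\Lambda=2j$ and choose a smooth $u$ with $4j\|u-f\|_2^2<1/j$. Since $|g-f|^2\le2|g-u|^2+2|u-f|^2$, every locally Lipschitz embedding $g$ satisfies
$$
\mathcal I(g)\geq\mathcal I(f)+\frac1j-4j\|u-f\|_2^2 ,
$$
and the right hand side is a constant larger than $\mathcal I(f)$.
\end{proof}

\end{document}
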